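\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathfrak M}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tor}{\operatorname{Tor}}

\title{Coinvariants of loop algebras at the critical level and Frobenius splitting of moduli of parabolic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study coinvariants of critical level modules for loop algebras in characteristic $p$. The main result is that, if $G$ is a simply connected simple group with Coxeter number $h$ and $p\ge 2h-1$, then the moduli of parabolic $G$-bundles are Frobenius split for every smooth projective curve and every set of marked points. For $G=SL_2$, this proves a conjecture of Mehta and Ramadas. In genus zero, it says that the algebra of fusion invariants of evaluation Weyl modules for the hyper loop algebra is Frobenius split for all values of the evaluation parameters.
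\end{abstract}

\section*{Introduction}

The finite-dimensional representations of hyper loop algebras were first studied in \cite{JM} and, in the twisted case, in \cite{BM}. A central question there is whether properties known in characteristic zero, or for generic evaluation parameters, survive for all parameters in characteristic $p$. For a simple algebraic group $G$, many such questions are settled by one fact: the algebra formed by the duals of the Weyl modules, i.e., the total coordinate ring of the flag variety, is Frobenius split (see \cite{BK}). For loop algebras, the corresponding algebra is formed by the invariants of given level in the duals of tensor products of evaluation Weyl modules. It is the total coordinate ring of the moduli stack of parabolic $G$-bundles on the projective line, marked at the evaluation parameters. It is therefore natural to ask whether the moduli of parabolic bundles on a curve are always Frobenius split.

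Mehta and Ramadas \cite{MR} proved that this is so for bundles of rank two with fixed determinant on a generic curve, when $p\ge5$. They conjectured that the same holds for every smooth curve (see also the introduction of \cite{SZ1}, where the conjecture is extended to higher rank). Sun and Zhou proved a characteristic zero analogue in \cite{SZ1}, and treated generic pointed curves in rank $r$, for $p>3r$, in \cite{SZ2}. These results in positive characteristic give no information about a prescribed curve.

The goal of this paper is to prove Frobenius splitting for every smooth projective curve, every set of marked points, and every simply connected simple group $G$, provided $p\ge 2h-1$, where $h$ is the Coxeter number (Theorem \ref{t:main}). For $SL_2$ the condition reads $p\ge3$, so the conjecture of Mehta and Ramadas follows (Corollary \ref{c:moduli}).

Our method is representation theoretic. The Frobenius direct image of a certain line bundle on the moduli stack has fibers dual to coinvariants of Verma modules at the critical level. The center of the affine algebra decomposes this direct image into summands indexed by the opers with nilpotent $p$-curvature. We show that the summand attached to an admissible oper, in the sense of Mochizuki, is a direct sum of line bundles. Any one of these line bundles yields a splitting.

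Section \ref{s:algs} reviews opers and the Feigin--Frenkel center, and reduces the center modulo $p$. The center in characteristic $p$ is studied in \cite{AW,DL}; we include short proofs of the two facts that we need, without claiming novelty for them. In Section \ref{s:opers}, we use the tame version of Belyi's theorem to show that every curve carries an admissible oper once enough points are marked. We also adapt to arbitrary $G$ the tangent space computation behind Mochizuki's theorem on the smoothness of the admissible locus \cite{Mo}.

Section \ref{s:coinv} contains the main step. The action of the center on coinvariants is that of Beilinson and Drinfeld \cite{BD}, which was studied in characteristic $p$ in \cite{BT}. The difficulty is that the scheme of nilpotent opers may be nonreduced at an admissible point. We overcome it by deforming the Verma modules with Hayashi's derivations \cite{Ha}, and prove that the coinvariants are free of rank one over the local ring of that scheme (Theorem \ref{t:free}). The main theorem and its consequences are proved in Section \ref{s:main}. We do not treat the primes $p<2h-1$ or twisted groups.

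\section{The algebras}\label{s:algs}

Throughout, $G$ is a simply connected simple algebraic group of rank $n$, with Coxeter number $h$ and dual Coxeter number $h^\vee$. We fix an algebraically closed field $\F$ of characteristic
$$p\ge 2h-1 .$$
We let $\mathbb A$ be the ring of Witt vectors of $\F$ and $\mathbb K$ its field of fractions. Frobenius twists are denoted by a superscript $(1)$.

\subsection{Simple Lie algebras and opers}

Let $\lie g=\lie n^-\oplus\lie h\oplus\lie n^+$ be the Lie algebra of $G$, with positive roots $R^+$, highest root $\theta$, and half sum of positive roots $\rho$. Let $\check{\lie g}$ be the Langlands dual Lie algebra, whose Cartan subalgebra is $\lie h^*$. Fix a principal $\lie{sl}_2$-triple $\{w_1,2\rho,y\}$ in $\check{\lie g}$, where $y$ is the sum of the negative simple root vectors.

The eigenvalues of $\ad(2\rho)$ are at most $2h-2<p$. Hence, over $\mathbb A$ and over $\F$, the $\lie{sl}_2$-module $\check{\lie g}$ decomposes as it does in characteristic zero. The highest weights of the summands are $2e_1,\dots,2e_n$, where $1=e_1\le\dots\le e_n=h-1$ are the exponents. Let $w_1,\dots,w_n$ be highest-weight vectors, defined over $\mathbb Z_{(p)}$, and let $\lie v$ be their span. The algebra of invariant polynomials on $\check{\lie g}$ has unique generators $P_j$, of degrees $e_j+1$, such that
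$$P_j\Big(y+\sum_i c_iw_i\Big)=c_j .$$
By Chevalley's restriction theorem, we may also regard the $P_j$ as generators of $S(\lie g)^G$.

Let $t$ be a coordinate on a smooth curve, or on a formal disc, possibly punctured. Every $\check{\lie g}$-oper has a unique representative
$$\nabla_v=\partial+y+v,\qquad v=\sum_j v_j(t)\,w_j,\qquad \partial=d/dt .$$
Under changes of coordinate, $v_1$ transforms as a projective connection and $v_j$, for $j>1$, as a section of $K^{e_j+1}$, where $K$ is the canonical bundle (see \cite{BD} or \cite[Chapter 4]{Fr}). For an $\lie h^*$-valued function $b$, let $\mu(b)$ be the element $v$ representing the connection $\partial+y+b$. The coordinates $\mu_j(b)$ are differential polynomials in $b$ over $\mathbb Z_{(p)}$.

We recall the Drinfeld--Sokolov vector fields \cite{DS}. Let $v\in\lie v((t))$ and $\xi\in\lie v^*((t))$. There is a unique $\tilde\xi\in\check{\lie g}((t))$ whose pairing with $\lie v$ is $\xi$ and such that $\nabla_v\tilde\xi\in\lie v((t))$, where $\nabla_v$ acts through the adjoint representation. It is found by solving a triangular system, and its entries are differential polynomials in $\xi$ and $v$ over $\mathbb Z_{(p)}$. Set
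$$X_\xi(v)=\nabla_v\tilde\xi .$$
This is the Hamiltonian vector field of the function $v\mapsto\Res\langle\xi,v\rangle dt$.

\subsection{The $p$-curvature}

Over $\F$, the $p$-curvature $\psi=\nabla_v^p$ is a horizontal section of $\check{\lie g}$. Set $\Psi_j(v)=P_j(\psi)$. This is a differential polynomial in $v$ which is annihilated by $\partial$. Intrinsically, it is a section of the $(e_j+1)$-th power of the canonical bundle of the Frobenius twist of the curve.

\begin{lem}\label{l:pcurv}
\begin{enumerate}[(a)]
\item Assign degree $e_i+1$ to $v_i$ and to all its derivatives. Then $\Psi_j(v)=v_j^p+{}$terms of lower degree.
\item $\Psi_j(\mu(b))=P_j(b^p+\partial^{p-1}b)$, where $b^p$ is computed in the coordinates given by the simple coroots of $\lie g$.
\item If the connection is varied in the direction of a $\check{\lie g}$-valued function $q$, the derivative of $\Psi_j$ is $d\Psi_j(q)=\partial^{p-1}\big(dP_j(\psi)(q)\big)$.
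\end{enumerate}
\end{lem}

\begin{proof}
Rescaling $t$ shows that $\Psi_j$ is homogeneous of weight $p(e_j+1)$ if $\partial^rv_i$ has weight $e_i+1+r$. For constant $v$, we have $\psi=(y+v)^{[p]}$ and, hence, $\Psi_j=v_j^p$. This proves (a). The $p$-curvature of $\partial+y+b$ lies in the negative Borel subalgebra and has Cartan component $b^p+\partial^{p-1}b$, which gives (b). By Jacobson's formula, the variation of $\psi$ is $\nabla_v^{p-1}q$. Since $dP_j(\psi)$ is horizontal, (c) follows.
\end{proof}

\subsection{Loop algebras at the critical level}

Let $\hat{\lie g}$ be the affine Kac--Moody central extension of $\lie g((t))$, and write $x_r=x\otimes t^r$. A module is \emph{critical} if it is smooth and has level $-h^\vee$. Let $V\cong U(t^{-1}\lie g[t^{-1}])$ be the critical vacuum module, with its vertex algebra structure, and let $S(t)$ denote the field attached to $S\in V$. On the zero weight space of $V$ we have the Harish-Chandra homomorphism $\gamma$, with values in $U(t^{-1}\lie h[t^{-1}])$. We identify the latter with the algebra of functions of $b\in\lie h^*[[t]]$ by setting $\langle b(t),x\rangle=\sum_{r\ge0}x_{-r-1}t^r$ for $x\in\lie h$.

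Let $z$ be a central element at the critical level, and let $\tilde z$ be a lift of $z$ to level $-h^\vee+\kappa$. Then $\kappa^{-1}[\tilde z,\,\cdot\,]$, evaluated at $\kappa=0$, is a continuous derivation of the completed enveloping algebra at the critical level \cite{Ha}.

If $C$ is a smooth projective curve and $D\subset C$ is a nonempty finite set, we put $C^\circ=C\setminus D$ and choose a formal coordinate at each point of $D$. Let $\hat{\lie g}_D$ be the direct sum of the copies of $\hat{\lie g}$ at these points, with the central elements identified. It contains $\lie g\otimes\OO(C^\circ)$ as a subalgebra.

The next theorem collects known results. Parts (a) to (d) are due to Feigin and Frenkel; see \cite[Chapters 4, 8, 9]{Fr} and, for the description of the Miura map by $\gamma$, \cite[\S13.1]{Mol}. Part (e) goes back to \cite{BD}. It follows from (b) and the equality of Lie algebra and vertex algebra coinvariants \cite[\S9.3]{FB}.

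\begin{thm}\label{t:FF}
In characteristic zero, there exist $G[[t]]$-invariant vectors $S_1,\dots,S_n\in V$ with the following properties.
\begin{enumerate}[(a)]
\item The symbol of $S_j$ is $P_j$, evaluated on $\lie g\otimes t^{-1}$, and $\gamma(S_j)=\mu_j(b)|_{t=0}$.
\item The coefficients of the fields $S_j(t)$ are central and $G((t))$-invariant, and the $S_j(t)$ transform like the $v_j(t)$ under changes of coordinate. Thus, functions of an oper on the punctured disc act on critical modules via $v_j(t)\mapsto S_j(t)$.
\item On the Verma module of highest weight $-\rho$, we have
\begin{equation}\label{e:nilp}
v_1(t)=-\tfrac14t^{-2}+O(t^{-1}),\qquad v_j(t)=O(t^{-e_j})\quad\text{for}\quad j>1 .
\end{equation}
\item For $\xi\in\lie v^*((t))$, let $D_\xi$ be the derivation attached to $\sum_j\Res\xi_j(t)S_j(t)dt$. It acts on functions of opers as the vector field $X_\xi$, up to a fixed unit of $\mathbb Z_{(p)}$, which we absorb in $D_\xi$.
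\item Let $N$ be a critical $\hat{\lie g}_D$-module, $v^0$ an oper on $C^\circ$, and $\xi\in\Gamma(C^\circ,K^{-e_j})$. Then $\sum_{x\in D}\Res_x\xi\,(S_j-v^0_j)$ acts as zero on $N/(\lie g\otimes\OO(C^\circ))N$. In other words, the center acts on coinvariants through functions of opers on $C^\circ$.\hfill\qedsymbol
\end{enumerate}
\end{thm}

\subsection{Reduction modulo $p$}

Over $\F$, the map $\gamma$ is injective on $V^{G[[t]]}$. Indeed, if an invariant vector lies in the kernel, then its symbol is a $G[[t]]$-invariant polynomial on $\lie g^*[[t]]$ that vanishes on $\lie h^*[[t]]$. Such a polynomial is zero, since every series with regular semisimple constant term is conjugate to an element of $\lie h^*[[t]]$.

\begin{prop}\label{p:red}
The vectors $S_j$ are defined over $\mathbb A$, and their reductions satisfy Theorem \ref{t:FF} over $\F$.
\end{prop}

\begin{proof}
Let $a\ge0$ be minimal such that $p^aS_j$ is defined over $\mathbb A$. This vector is fixed by the root subgroups of $G(\mathbb A[[t]])$, so its reduction is a nonzero $G[[t]]$-invariant vector. If $a>0$, this reduction is in the kernel of $\gamma$, because $\mu_j$ is defined over $\mathbb A$. Therefore, $a=0$.

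Parts (a) to (d) are identities in torsion-free $\mathbb A$-modules which hold over $\mathbb K$. Hence, they hold over $\mathbb A$ and over $\F$. For the invariance in (b), we use that $G(\F((t)))$ is generated by root subgroups. For (e), lift $C$, $D$, the coordinates, $v^0$, and $\xi$ to $\mathbb A$. It suffices to consider the module $N$ induced from the trivial representation of $\bigoplus_{x\in D}t^m\lie g[[t]]$, with $m\ge1$. Since $H^0(C,\OO(-mD))=0$ and $H^1(C,\OO(-mD))$ is free over $\mathbb A$, the PBW theorem shows that the coinvariants of $N$ are free over $\mathbb A$. The same argument then applies.
\end{proof}

For $x\in\hat{\lie g}$, the element $\iota(x)=x^p-x^{[p]}$ is central in $U(\hat{\lie g})$. The map $\iota$ is additive, $p$-semilinear, and equivariant for the adjoint action. The image of the central element acts as zero on critical modules. For $x\in\lie g$, the field attached to the vector $\iota(x_{-1})\in V$ is
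$$\iota_x(t)=\sum_{r\in\mathbb Z}\iota(x_r)\,t^{-p(r+1)}$$
(see \cite{AW}). Let $P_j(\iota(t))$ be the field obtained by substituting $\iota_x(t)$ in $P_j\in S(\lie g)^G$ for each element $x$ of a Chevalley basis.

\begin{prop}\label{p:pcenter}
On every critical module, $\Psi_j(S(t))=P_j(\iota(t))$.
\end{prop}

\begin{proof}
The two sides are the fields attached to $G[[t]]$-invariant vectors of $V$. For the right-hand side, this follows from the equivariance of $\iota$ and the fact that $\iota(\lie g[[t]])$ annihilates the vacuum. Thus, it suffices to compare the images of these vectors under $\gamma$. By Theorem \ref{t:FF}(a) and Lemma \ref{l:pcurv}(b), the left-hand side gives $P_j(b^p+\partial^{p-1}b)|_{t=0}$. On the right-hand side, $\gamma$ annihilates all monomials involving root vectors. For $x\in\lie h$ in the Chevalley basis, $\iota(x_{-1})=x_{-1}^p-x_{-p}$ is the value at $t=0$ of $\langle b^p+\partial^{p-1}b,x\rangle$. Hence, the two images agree.
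\end{proof}

\section{Opers on pointed curves}\label{s:opers}

From now on, we work over $\F$. Let $C$ be a smooth connected projective curve of genus $g$, and let $D\subset C$ be a finite set with $|D|\ge3$.

\subsection{Nilpotent opers}

Let $\Op$ be the space of opers on $C^\circ$ satisfying \eqref{e:nilp} at every point of $D$. The bundles $K^{e_j+1}(e_jD)$ have no first cohomology. Hence, $\Op$ is an affine space over
$$B=\bigoplus_{j=1}^nH^0\big(C,K^{e_j+1}(e_jD)\big),\qquad \dim B=d:=(g-1)\dim G+|D|\,|R^+| .$$
After the gauge transformation by $\rho(t)$, an oper satisfying \eqref{e:nilp} becomes a logarithmic connection with regular nilpotent residue. At $t=0$, its $p$-curvature along $t\partial$ is minus that residue. Thus, $\Psi_j$ has a pole of order at most $e_j$ on $C^{(1)}$, and we get a morphism
$$\Psi=(\Psi_1,\dots,\Psi_n):\Op\to B^{(1)} .$$
It is finite and flat by Lemma \ref{l:pcurv}(a). Set $P=\F[\Op]$, let $I\subset P$ be the ideal of the fiber $\Psi^{-1}(0)$, and put
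$$A=P/I .$$
This is a finite-dimensional complete intersection. Its points are the \emph{nilpotent} opers. For such a point $\chi$ and a $P$-module $N$, we denote the localization by $N_\chi$.

\subsection{Admissible opers}

Call an oper \emph{principal} if $v_j=0$ for all $j>1$. It is then induced from an $\lie{sl}_2$-oper, and its $p$-curvature lies in the principal $\lie{sl}_2$. Horizontality gives
\begin{equation}\label{e:psi}
\psi=\phi\,y-\phi'\rho+\big(v_1\phi-\tfrac12\phi''\big)w_1
\end{equation}
for some function $\phi$. If the oper belongs to $\Op$, the functions $\phi$ define a section of $K(D)^{p-1}$. This section does not vanish at the points of $D$, by the above formula for the $p$-curvature along $t\partial$.

\begin{defn}
A principal nilpotent oper is \emph{admissible} if $\phi$ has no zero of order greater than $2$.
\end{defn}

By \eqref{e:psi}, this means that $\psi$ vanishes nowhere. Thus, these are the nilpotent admissible indigenous bundles of \cite{Mo}.

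\begin{prop}\label{p:belyi}
Every finite subset $Z\subset C$ is contained in a finite set $D$ for which $\Op$ has an admissible point.
\end{prop}

\begin{proof}
Suppose first that $C=\mathbb P^1$ and $D=\{0,1,\infty\}$. Then $H^0(K^2(D))=0$, so there is a unique principal oper and it is nilpotent. If $\phi$ had a zero of order greater than $2$, then $\psi$ would vanish at that point. A horizontal section can only vanish to an order divisible by $p$, so $\phi$ would have a zero of order at least $p$. This is impossible, because $\phi\neq0$ and $K(D)^{p-1}$ has degree $p-1$. Hence, this oper is admissible.

Next, suppose $\F=\overline{\F}_p$. We recall the proof of the tame Belyi theorem \cite{Sa}. Since $p$ is odd, there is a finite separable map $\beta_0:C\to\mathbb P^1$ with ramification indices at most $2$ \cite[Proposition 8.1]{Fu}. Choose a finite field $\F_q$ such that $\mathbb P^1(\F_q)$ contains $\beta_0(Z)$ and the branch points. Then $\beta=\beta_0^{\,q-1}$ is tamely ramified, and it is \'etale outside $D=\beta^{-1}\{0,1,\infty\}\supseteq Z$. Therefore, $\beta^*\big(K(0+1+\infty)\big)=K(D)$, and the pullback of the above oper is a principal element of $\Op$. Its $p$-curvature and its section $\phi$ are also obtained by pullback. The zeros of $\phi$ lie where $\beta$ is \'etale, so this oper is admissible.

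In general, $(C,Z)$ comes from a family over $T=\operatorname{Spec}R$, where $R\subset\F$ is a finitely generated $\overline{\F}_p$-algebra. Apply the previous paragraph to a closed fiber. After replacing $T$ by an integral \'etale neighborhood of the closed point, the additional marked points extend to disjoint sections. By Lemma \ref{l:pcurv}(a) for $\lie{sl}_2$, the principal nilpotent opers form a finite flat scheme over $T$. Admissibility is an open condition, so there is an admissible point over the generic point of $T$. Its residue field is algebraic over the fraction field of $R$ and, hence, embeds in $\F$ over $R$.
\end{proof}

\subsection{The derivative of $\Psi$ at an admissible oper}

A variation of an oper on $C^\circ$ is an element $q=(q_j)$ of $\bigoplus_j\Gamma(C^\circ,K^{e_j+1})$. A variation on the punctured disc at $x\in D$ is called \emph{tame} if each $q_j$ has a pole of order at most $e_j$, i.e., if it preserves \eqref{e:nilp}.

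\begin{prop}\label{p:surj}
Let $\chi$ be admissible and $a\in B^{(1)}$. There exist a variation $q$ on $C^\circ$ and elements $\xi_x\in\lie v^*((t))$, $x\in D$, such that $d\Psi_\chi(q)=a$ and $q-X_{\xi_x}(\chi)$ is tame at every $x\in D$.
\end{prop}

\begin{proof}
Where $\phi\ne0$, the nilpotent element $\psi$ is conjugate to $\phi y$ by an element of the form $\exp(cw_1)$, and such elements fix $\lie v$ pointwise. Hence, $dP_j(\psi)(w_i)=\delta_{ij}\phi^{e_j}$, and Lemma \ref{l:pcurv}(c) gives
$$d\Psi_j(q)=\partial^{p-1}(\phi^{e_j}q_j).$$
This is an $\OO_{C^{(1)}}$-linear map from the Frobenius direct image of $K^{e_j+1}(e_jD)$ to the corresponding bundle on $C^{(1)}$. We claim that it is surjective. At a point of $C^\circ$, the function $\phi^{e_j}$ vanishes to some order $m\le2e_j\le p-1$, and $\partial^{p-1}(t^m\F[[t]])=\F[[t^p]]$. At a point of $D$, the function $\phi$ has a pole of order exactly $p-1$. Thus, $\phi^{e_j}q_j$ ranges over $t^{-pe_j}\F[[t]]$, which $\partial^{p-1}$ maps onto $t^{-pe_j}\F[[t^p]]$. This proves the claim.

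Since $C^\circ$ is affine, there exists $q$ with $d\Psi_\chi(q)=a$. At each $x\in D$, there also exists a tame $q_x$ with $d\Psi_\chi(q_x)=a$. It remains to prove that, on the punctured disc, the kernel of $d\Psi_\chi$ is the image of $\xi\mapsto X_\xi(\chi)$.

Both maps are linear over $\F((t^p))$, and the kernel of $d\Psi_\chi$ has dimension $(p-1)n$. The image is contained in the kernel, because
$$\partial^{p-1}\big(dP_j(\psi)(\nabla\tilde\xi)\big)=\partial^p\big(dP_j(\psi)(\tilde\xi)\big)=0 .$$
If $X_\xi(\chi)=0$, then $\tilde\xi$ is horizontal and, hence, commutes with $\psi$. As $\psi$ is regular nilpotent, its centralizer has dimension $n$ over $\F((t))$. Horizontal sections that are independent over $\F((t^p))$ remain independent over $\F((t))$. Therefore, the kernel of $\xi\mapsto X_\xi(\chi)$ has dimension at most $n$, and its image has dimension at least $pn-n$.
\end{proof}

\section{Coinvariants}\label{s:coinv}

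\subsection{Parabolic bundles}

Let $\M_D$ be the stack of $G$-bundles on $C$ with a reduction to a Borel subgroup at each point of $D$. It is smooth and irreducible, and is a flag bundle over $\operatorname{Bun}_G$. For a point $E$, let $\lie i_E\subset\lie g_E$ be the sheaf of sections whose values at the points of $D$ lie in the chosen Borel subalgebras. The tangent complex at $E$ is $R\Gamma(C,\lie i_E)[1]$, and $\dim\M_D=-\chi(\lie i_E)=d$.

Let $\M^\circ$ be the open substack where $H^0(\lie i_E)=0$. It is a smooth Deligne--Mumford stack, with tangent spaces $T_E=H^1(\lie i_E)$. The dual space $T_E^*=H^0(\lie i_E^*\otimes K)$ consists of Higgs fields with nilpotent residues. Applying the $P_j$ gives the Hitchin map
$$\operatorname{Hit}_E:T_E^*\to B .$$
The proof of part (b) below is the dimension count of Laumon and Faltings \cite{La,Fa1}. We include it because we need it for parabolic bundles in characteristic $p$.

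\begin{lem}\label{l:geom}
There exists $r_0$, depending only on $C$ and $G$, such that the following hold if $|D|\ge r_0$.
\begin{enumerate}[(a)]
\item The complement of $\M^\circ$ has codimension at least $3$, and $H^1(\M^\circ,\OO)=0$.
\item The map $\operatorname{Hit}_E$ is finite for some $E\in\M^\circ$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a quasi-compact open substack of $\operatorname{Bun}_G$ whose complement has codimension at least $3$. On it, $\dim H^0(\lie g_E)\le c_1$, and a nonzero section of $\lie g_E$ vanishes at no more than $c_2$ points, for some constants $c_1,c_2$. The Borel subalgebras containing a given nonzero element of $\lie g$ form a proper closed subset of the flag variety. Hence, the flags for which $H^0(\lie i_E)\neq0$ form a set of codimension at least $|D|-c_1-c_2$. Take $r_0=c_1+c_2+3$. Then $H^1(\M^\circ,\OO)=H^1(\M_D,\OO)=H^1(\operatorname{Bun}_G,\OO)$. The last group is zero, since the Picard functor of $\operatorname{Bun}_G$ is the constant group $\mathbb Z$ \cite[Theorem 17]{Fa2}.

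For (b), we may assume that $\F$ is uncountable. The map $\operatorname{Hit}_E$ is homogeneous, so it suffices to show that a general $E$ has no nonzero nilpotent Higgs field $\vartheta\in T_E^*$. Let $e$ be a nilpotent element, and let $\lie g=\bigoplus_j\lie g_j$ be the grading given by an associated cocharacter. As $p$ is very good, the orbit map of $e$ is separable, its centralizer lies in the parabolic subgroup $Q$ with Lie algebra $\lie g_{\ge0}$, and $[\lie g_{\ge0},e]=\lie g_{\ge2}$ \cite[\S5]{Ja}.

Suppose $\vartheta$ is generically conjugate to $e$. It then determines a reduction of $E$ to $Q$, first generically and then on all of $C$. This reduction gives a filtration of $\lie i_E$ by subbundles $\lie i_{\ge j}$. Fix the relative positions of the reduction and the flags at $D$. The deformations of $E$, the reduction, and $\vartheta$ are controlled by the complex
$$\lie i_{\ge0}\xrightarrow{\ \ad\vartheta\ }(\lie i_E/\lie i_{\ge-1})^*\otimes K .$$
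The differential is generically surjective, so the second hypercohomology vanishes. Therefore, the stack of these data has dimension at most
$$-\chi(\lie i_{\ge0})-\chi(\lie i_E/\lie i_{\ge-1})=d+\chi(\lie i_{-1}),\qquad\text{where}\quad\lie i_{-1}=\lie i_{\ge-1}/\lie i_{\ge0}.$$
The form $\vartheta([\cdot,\cdot])$ gives a generically bijective map $\lie i_{-1}\to\lie i_{-1}^*\otimes K$. Thus, $\chi(\lie i_{-1})\le-\chi(\lie i_{-1})$, and the dimension is at most $d$. Since $\vartheta$ can be rescaled, the image of this stack in $\M^\circ$ has dimension less than $d$. There are only countably many such stacks, and (b) follows.
\end{proof}

For the remainder of the section, we assume $|D|\ge r_0$.

\subsection{The modules $U_E$ and $H_E$}

Let $\lie i\subset\hat{\lie g}_D$ be the direct sum of the Iwahori subalgebras. Let $M$ be the critical module induced from the character $-\rho$ of each summand of $\lie i$, i.e., the tensor product of the Verma modules.

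Given $E\in\M^\circ$, choose trivializations on the formal discs at $D$ which are compatible with the flags. Then $\lie a=\Gamma(C^\circ,\lie g_E)$ becomes a restricted subalgebra of $\hat{\lie g}_D$, and
$$\lie a\cap\lie i=0,\qquad \Big(\bigoplus_{x\in D}\lie g((t))\Big)\Big/(\lie a+\lie i)=T_E .$$
The bundle $E$ is trivial on $C^\circ$, so $\lie a$ is conjugate to $\lie g\otimes\OO(C^\circ)$ under the loop group. By Theorem \ref{t:FF}(b), part (e) of that theorem applies to $\lie a$. Set
$$U_E=M/\lie aM .$$
By the PBW theorem, $M$ is free over $U(\lie a)$, and $\operatorname{gr}U_E=S(T_E)=\F[T_E^*]$. There are two commuting actions on $U_E$.

First, $U_E$ is a $P$-module, by parts (c) and (e) of Theorem \ref{t:FF}. By part (a), the associated graded action of $\operatorname{gr}P=\F[B]$ is the one given by $\operatorname{Hit}_E$.

Second, $\iota(\lie a)$ and $\iota(\lie i)$ act as zero on $U_E$. Hence, the elements $\iota(x)$ define an action of $\mathcal Z=S(T_E^{(1)})$. The symbol of $\iota(x)$ is $x^p$, so $U_E$ is free of rank $p^d$ over $\mathcal Z$. Let $\lie m\subset\mathcal Z$ be the augmentation ideal and set
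$$H_E=U_E/\lie mU_E .$$

Proposition \ref{p:pcenter} relates the two actions. For every linear form $\lambda$ on $B^{(1)}$, the function $\lambda\circ\Psi\in P$ acts on $U_E$ as $\lambda\circ\operatorname{Hit}_E^{(1)}\in\lie m$. In particular, $H_E$ is an $A$-module.

These modules are dual to the fibers of a vector bundle. Let $\mathfrak X$ be the stack of $G$-bundles with trivializations on the formal discs at $D$. The central extension of the loop group acts on the line bundle $\det R\Gamma(C,\lie g_E)^{-1}$ over $\mathfrak X$, with level $2h^\vee$ (see \cite{BL,Fa2}). The $\frac{p-1}2$-th power of this bundle has level $(p-1)h^\vee$, which is critical in $\F$. Let $\mathcal L$ be the line bundle on $\M_D$ whose local sections are the local sections of this power on which each Iwahori subgroup acts by the character $(p-1)\rho$. Let $F:\M^\circ\to\M^{\circ(1)}$ be the Frobenius morphism and set
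$$\mathcal F=F_*\mathcal L .$$
This is a vector bundle of rank $p^d$.

\begin{prop}\label{p:fibers}
The algebra $A$ acts on $\mathcal F$ by $\OO$-linear endomorphisms, and the fiber of $\mathcal F^*$ at $E$ is isomorphic to $H_E$ as an $A$-module.
\end{prop}

\begin{proof}
The algebra $\hat{\lie g}_D$ acts on local sections over $\mathfrak X$ by differential operators that commute with $p$-th powers of functions. The coefficients of the fields $S_j(t)$ are Iwahori invariant, so they act on $\mathcal F$ by $\OO$-linear maps.

Let $m$ be the generator of $M$. For $u\in U(\hat{\lie g}_D)$ and a local section $s$ of $\mathcal L$ near $E$, pair $um$ with $s$ by evaluating $us$ at the chosen point of $\mathfrak X$. This is well defined, since $(p-1)\rho=-\rho$ as characters of $\lie i$. It factors through $U_E$, because $\lie a$ is the stabilizer of the point. It factors through $H_E$, because an action that comes from a group is restricted, so that each $\iota(x)$ acts as zero. We obtain a pairing between $H_E$ and the fiber of $\mathcal F$, which is compatible with the action of the center.

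On associated graded spaces, this is the differentiation pairing between the quotients of $S(T_E)$ and $S(T_E^*)$ by the $p$-th powers of the linear elements. Hence, it is perfect. Finally, the relations defining $A$ hold on every fiber of $\mathcal F$. They hold on $\mathcal F$ because $\M^\circ$ is reduced.
\end{proof}

\begin{prop}\label{p:dim}
For every nilpotent oper $\chi$ and every $E\in\M^\circ$, we have $\dim(H_E)_\chi=\dim A_\chi$.
\end{prop}

\begin{proof}
The left-hand side is the rank of the direct summand $\mathcal F_\chi$ of $\mathcal F$, so it does not depend on $E$. Choose $E$ as in Lemma \ref{l:geom}(b). Then $\F[T_E^*]$ is free over $\F[B]$ of some finite rank $N\ge1$. Hence, $U_E$ is free of rank $N$ over $P$, and $U_E/IU_E\cong A^N$.

On the other hand, $IU_E=JU_E$, where $J\subset\mathcal Z$ is generated by the components of $\operatorname{Hit}_E^{(1)}$. The local algebra $\mathcal Z/J$ has length $N$, and $U_E$ is free over $\mathcal Z$. Therefore, $U_E/JU_E$ has a filtration by $P$-submodules with $N$ quotients isomorphic to $H_E$. Localizing at $\chi$, we get $N\dim A_\chi=N\dim(H_E)_\chi$.
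\end{proof}

\subsection{Freeness}

The next lemma is a form of the principle that a module which lifts to first order has finite projective dimension (cf.\ \cite{ADS}). Given a self-extension $0\to H\to H'\to H\to0$, we denote the composition $H'\to H\to H'$ by $\varepsilon$.

\begin{lem}\label{l:lift}
Let $R$ be a regular local ring of dimension $d$, let $f_1,\dots,f_d$ be a maximal regular sequence, and let $H$ be a finitely generated module over $\bar R=R/(f_1,\dots,f_d)$. Suppose that, for each $i$, the $R$-module $H$ has a self-extension $H_i$ on which $f_j$ acts as $\delta_{ij}\varepsilon$ for all $j$. Then $H$ is free over $\bar R$.
\end{lem}

\begin{proof}
Let $k$ be the residue field, and let $(\Lambda,\delta)$ be the Koszul resolution of $k$ over $R$. Choose $\eta_j\in\Lambda_1$ with $\delta\eta_j=f_j$. Left multiplication by $\eta_j$ satisfies $\delta\eta_j+\eta_j\delta=f_j$. Hence, it defines an operator of degree $1$ on $\Tor^R(N,k)$ for every $\bar R$-module $N$.

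Put $T=\Tor^R(H,k)$, and let $\partial_i:T\to T$ be the connecting map of $H_i$, which has degree $-1$. Let $\tilde c\in H_i\otimes\Lambda$ lift a cycle $c$. Then
$$\delta(\eta_j\tilde c)=f_j\tilde c-\eta_j\delta\tilde c,\qquad\text{so that}\qquad \partial_i\eta_j+\eta_j\partial_i=\delta_{ij}.$$

Given $c\in T_1$, set $c'=c-\sum_j\eta_j\partial_jc$. Since $T_{-1}=0$, we have $\partial_ic'=0$ for all $i$. It follows that
$$c'=\partial_d\cdots\partial_1\,\eta_1\cdots\eta_d\,c'=0,$$
because $T_{d+1}=0$. Thus, $T_1=\sum_j\eta_jT_0$.

Now take a surjection $\bar R^m\to H$ with $m$ minimal. It is bijective on $\Tor_0^R(\cdot,k)$ and commutes with the $\eta_j$. Hence, it is surjective on $\Tor_1^R(\cdot,k)$. Its kernel $N$ therefore satisfies $N\otimes_Rk=0$, and $N=0$ by Nakayama's lemma.
\end{proof}

\begin{thm}\label{t:free}
If $\chi$ is admissible, then $(H_E)_\chi$ is free of rank one over $A_\chi$ for every $E\in\M^\circ$.
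\end{thm}

\begin{proof}
By Proposition \ref{p:dim}, it suffices to prove freeness. Write $H=H_E$. Fix $a\in B^{(1)}$, and choose $q$ and $\xi=(\xi_x)_{x\in D}$ as in Proposition \ref{p:surj}. Let $D_\xi$ be the sum of the derivations $D_{\xi_x}$. Let $M_\varepsilon$ be the module $M\otimes\F[\varepsilon]$, where $\varepsilon^2=0$, with the action twisted by the automorphism $1+\varepsilon D_\xi$. It is a critical module, and it is a self-extension of $M$.

Since $M$ is free over $U(\lie a)$, the space $U_\varepsilon=M_\varepsilon/\lie aM_\varepsilon$ is a self-extension of $U_E$. The elements $\iota(x)$ are central at every level, so $D_\xi(\iota(x))=0$. Hence, $\iota(\lie i)$ acts as zero on $M_\varepsilon$, and $\mathcal Z$ acts on $U_\varepsilon$. Since $U_E$ is free over $\mathcal Z$, we get an exact sequence
$$0\to H\to H_\varepsilon\to H\to0,\qquad\text{where}\quad H_\varepsilon=U_\varepsilon/\lie mU_\varepsilon .$$

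We now determine the action of the center on $H_\varepsilon$. By Theorem \ref{t:FF}(e), it acts through functions of opers on $C^\circ$, and the poles of these opers can be bounded. Let $f$ be an affine function of the opers on the punctured discs which vanishes whenever \eqref{e:nilp} holds. By parts (c) and (d) of Theorem \ref{t:FF}, $f$ acts on $M_\varepsilon$ as $\varepsilon\,df(X_\xi)$.

The polar part of $X_\xi(v)$, taken modulo tame variations, depends polynomially on $v\in\Op$. Every such polar part comes from a variation on $C^\circ$, because $H^1(K^{e_j+1}(e_jD))=0$. Hence, there is a polynomial map $v\mapsto q(v)$ from $\Op$ to the variations on $C^\circ$ such that $q(v)-X_\xi(v)$ is tame at every point of $D$. Adding a constant element of $B$, we may assume that $q(\chi)=q$.

The previous two paragraphs show that $H_\varepsilon$ is scheme-theoretically supported on the image of the closed embedding
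$$\Op\times\operatorname{Spec}\F[\varepsilon]\longrightarrow\{\text{opers on }C^\circ\}\times\operatorname{Spec}\F[\varepsilon],\qquad v\mapsto v+\varepsilon q(v).$$
By means of this embedding, $H_\varepsilon$ becomes a module over $P[\varepsilon]$. In particular, it is a self-extension of $H$ as a $P$-module.

All the elements $\iota(x)$ act as zero on $H_\varepsilon$. By Proposition \ref{p:pcenter}, so do all the coefficients of
$$\Psi(v+\varepsilon q(v))=\Psi(v)+\varepsilon\,d\Psi_v(q(v)).$$
Choose a basis $\lambda_1,\dots,\lambda_d$ of the dual of $B^{(1)}$ and set $f_j=\lambda_j\circ\Psi\in P$. Extend each $\lambda_j$ linearly to differentials with arbitrary poles at $D$. We conclude that $f_j$ acts on $H_\varepsilon$ as $\varepsilon c_j$, where
$$c_j=-\lambda_j\big(d\Psi_v(q(v))\big)\in P\qquad\text{and}\qquad c_j(\chi)=-\lambda_j(a).$$

Let $a$ run over the basis dual to the $\lambda_j$, and localize at $\chi$. We obtain $d$ classes in $\operatorname{Ext}^1_{P_\chi}(H_\chi,H_\chi)$, and the corresponding $d\times d$ matrix of functions $c_j$ is invertible over $P_\chi$. The endomorphism of $H_\chi$ by which $f_j$ acts on a self-extension depends $P_\chi$-linearly on the class of the extension. Therefore, suitable $P_\chi$-linear combinations of these classes satisfy the hypothesis of Lemma \ref{l:lift} with $R=P_\chi$. Hence, $H_\chi$ is free over $A_\chi$.
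\end{proof}

\section{Frobenius splitting}\label{s:main}

\subsection{Statement of the main theorem}

By a \emph{Frobenius splitting} of a stack $\M$ we mean a family of additive maps
$$\varphi:H^0(\mathcal U,\mathcal N^p)\to H^0(\mathcal U,\mathcal N),$$
one for each open substack $\mathcal U$ and line bundle $\mathcal N$ on $\mathcal U$. We require these maps to be compatible with restrictions and isomorphisms, and to satisfy $\varphi(s^ps')=s\varphi(s')$ and $\varphi(1)=1$. For schemes, this is the usual notion \cite{BK}.

\begin{thm}\label{t:main}
Let $G$ be a simply connected simple group over an algebraically closed field of characteristic $p\ge2h-1$. Let $C$ be any smooth connected projective curve, and let $Z\subset C$ be any finite set. Then the stack $\M_Z$ of $G$-bundles on $C$ with Borel reductions at $Z$ is Frobenius split.
\end{thm}

\subsection{Proof of Theorem \ref{t:main}}

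By Proposition \ref{p:belyi}, there is a finite set $D\supseteq Z$, with $|D|\ge r_0$, for which $\Op$ has an admissible point $\chi$. Consider the direct summand $\mathcal F_\chi^*$ of $\mathcal F^*$. It is a vector bundle on $\M^{\circ(1)}$ with an action of $A_\chi$. By Proposition \ref{p:fibers} and Theorem \ref{t:free}, all its fibers are free of rank one over $A_\chi$. Hence, it is a line bundle on $\M^{\circ(1)}\times\operatorname{Spec}A_\chi$.

The algebra $A_\chi$ is local Artinian, and $H^1(\M^\circ,\OO)=0$ by Lemma \ref{l:geom}(a). Therefore, this line bundle is pulled back from $\M^{\circ(1)}$. It follows that $\mathcal F_\chi$ is a nonzero direct sum of copies of a line bundle $\mathcal N_0$. In particular, there exist $\OO$-linear maps
$$\mathcal N_0\xrightarrow{\ i\ }F_*\mathcal L\xrightarrow{\ \pi\ }\mathcal N_0\qquad\text{with}\qquad\pi\circ i=\operatorname{id}.$$
Given a local function $f$ and a local generator $\nu$ of $\mathcal N_0$, set
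$$\varphi(f)=\pi\big(f\cdot i(\nu)\big)/\nu .$$
This does not depend on $\nu$, and it defines an $\OO$-linear map $F_*\OO\to\OO$ with $\varphi(1)=1$. Since $\F$ is perfect, we obtain a splitting of the absolute Frobenius morphism of $\M^\circ$. By the projection formula, it acts on sections of line bundles.

Finally, let $\mathcal U\subseteq\M_Z$ be open, and let $\mathcal U'$ be its preimage in $\M_D$. The map $\mathcal U'\to\mathcal U$ is a flag bundle. The stack $\mathcal U'$ is smooth, and the complement of $\M^\circ$ in it has codimension at least $2$. Hence, $H^0(\mathcal U,\mathcal N)=H^0(\mathcal U'\cap\M^\circ,\mathcal N)$ for every line bundle $\mathcal N$ on $\mathcal U$. Thus, $\varphi$ induces a splitting of $\M_Z$.\hfill\qedsymbol

\subsection{Moduli spaces}

\begin{cor}\label{c:moduli}
Let $C$ be any smooth connected projective curve over $\F$.
\begin{enumerate}[(a)]
\item Let $\mathcal U$ be an open substack of the stack of $G$-bundles with parabolic reductions of arbitrary types at finitely many points. Let $\pi:\mathcal U\to\mathbf M$ be a morphism to a scheme such that $\pi_*\OO=\OO$. Then $\mathbf M$ is Frobenius split. In particular, this applies to the moduli space of semistable $G$-bundles.
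\item If $p\ge2r-1$, the moduli space of semistable parabolic vector bundles of rank $r\ge2$ with fixed determinant is Frobenius split. This holds for all determinants, marked points, flag types, and weights. In particular, the conjecture of Mehta and Ramadas holds for all $p\ge3$.
\end{enumerate}
\end{cor}

\begin{proof}
The preimage of $\mathcal U$ in $\M_Z$ is a flag bundle over $\mathcal U$. Hence, the functions on an open subset of $\mathbf M$ are the functions on an open substack of $\M_Z$, and (a) follows from Theorem \ref{t:main}.

For (b), add a complete flag at one more point. Modifying the bundle along a step of this flag, we can make its degree divisible by $r$. After tensoring with a line bundle, we can then make its determinant trivial. This identifies the stack of bundles with the given determinant and complete flags with some $\M_Z$ for $G=SL_r$, where $h=r$. The moduli space is a GIT quotient, so the map to it from the stack of semistable objects satisfies $\pi_*\OO=\OO$. The proof of (a) now applies.
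\end{proof}

\begin{rem}
If $\mathbf M$ is projective, it follows that ample line bundles on $\mathbf M$ have no higher cohomology. If $\mathbf M$ is also smooth, then Kodaira's vanishing theorem holds on it \cite[\S1.2]{BK}. Suppose, moreover, that $\mathbf M$ is Fano, as it is for vector bundles of coprime rank and degree in genus at least $2$. Then $\mathbf M$ is globally $F$-regular. Indeed, a splitting is given by a section of $\omega_{\mathbf M}^{1-p}$, whose divisor has smooth affine complement, and \cite[Theorem 3.9]{SS} applies. Global $F$-regularity for arbitrary parabolic weights is proposed in \cite{SZ1}, and we do not prove it here.
\end{rem}

\subsection{Evaluation modules for hyper loop algebras}

We use the notation of \cite{BM}. Thus, $U_\F(\lie g)$ is the hyperalgebra of $\lie g$, and $W_\F(\lambda,a)$ is the module for the hyper loop algebra obtained from the Weyl module $W_\F(\lambda)$ by evaluation at $a\in\F^\times$. Fix distinct $a_1,\dots,a_r\in\F^\times$. Given a tuple $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_r)$ of dominant weights, set
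$$W(\boldsymbol\lambda)=W_\F(\lambda_1,a_1)\otimes\dots\otimes W_\F(\lambda_r,a_r).$$
For $\ell\ge0$, let $\mathcal V_\ell(\boldsymbol\lambda)$ be the space of $U_\F(\lie g)$-invariant linear forms on $W(\boldsymbol\lambda)$ which vanish on the images of the operators $(x_\theta^+\otimes t)^{(k)}$ for all $k>\ell$. In characteristic zero, these are the spaces of conformal blocks of level $\ell$ \cite{Be}. The dual of $W(\boldsymbol\lambda)$ is the space of sections of a line bundle on a product of $r$ flag varieties. Multiplication of sections makes
$$\mathcal R(a_1,\dots,a_r)=\bigoplus_{\ell,\boldsymbol\lambda}\mathcal V_\ell(\boldsymbol\lambda)$$
into a graded algebra.

\begin{cor}
If $p\ge2h-1$, then $\mathcal R(a_1,\dots,a_r)$ is Frobenius split for all distinct $a_1,\dots,a_r\in\F^\times$.
\end{cor}

\begin{proof}
Take $C=\mathbb P^1$ and $Z=\{a_1,\dots,a_r\}$, and let $\mathcal L_{\boldsymbol\lambda}$ be the line bundle on $\M_Z$ attached to $\boldsymbol\lambda$. Its sections on the open substack where the underlying bundle is trivial are the invariant linear forms $f$ on $W(\boldsymbol\lambda)$. The complement of this substack is an irreducible divisor $\Theta$, whose general point is a bundle of type $\theta^\vee$.

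Reglue the trivial bundle at $\infty$ by $\exp(u\,x_\theta^+\otimes t)$. This gives a family of bundles which extends to $u\in\mathbb P^1$ and meets $\Theta$ only at $u=\infty$. The intersection is transversal, since near that point the family is induced from the universal extension of $\OO(1)$ by $\OO(-1)$. Thus, $f$ has a pole of order at most $\ell$ along $\Theta$ if and only if the polynomial
$$\sum_{k\ge0}u^kf\big((x_\theta^+\otimes t)^{(k)}w\big)$$
has degree at most $\ell$ for all $w\in W(\boldsymbol\lambda)$. Therefore, $\mathcal V_\ell(\boldsymbol\lambda)=H^0(\M_Z,\mathcal L_{\boldsymbol\lambda}(\ell\Theta))$.

Theorem \ref{t:main} now gives maps $\mathcal V_{p\ell}(p\boldsymbol\lambda)\to\mathcal V_\ell(\boldsymbol\lambda)$. Extending them by zero on the remaining graded components, we obtain a splitting of $\mathcal R(a_1,\dots,a_r)$.
\end{proof}

\end{document}
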